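\documentclass[english]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\dist}{dist}
\newcommand{\one}{\mathbf{1}}
\newcommand{\proofof}[1]{\medskip\noindent\textbf{Proof of Lemma~\ref{#1}.}\ }

\begin{document}

\title{A PTAS for Unsplittable-Flow-Covering and\\
Scheduling with Job-Dependent Cost Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In single-machine scheduling with job-dependent cost functions, every job pays
an arbitrary non-decreasing function of its completion time, and the sum of the
payments is to be minimized. Already with uniform release dates this problem
contains weighted tardiness and the covering version of unsplittable flow on a
path (UFP-cover). The best known polynomial time approximation ratios are
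$4+\epsilon$ for the scheduling problem and $4$ for UFP-cover. Approximation
schemes were known only with quasi-polynomial running time and for
quasi-polynomially bounded input. We give a deterministic polynomial time
$(1+\epsilon)$-approximation algorithm for both problems, with no restriction on
the input numbers. The algorithm is a dynamic program. Its analysis shows that
some near-optimal solution splits recursively into subproblems that can each be
specified with logarithmically many bits.
\end{abstract}

\section{Introduction}

Many scheduling objectives share one form: each job is charged according to the
time at which it completes, and a schedule is judged by the sum of the charges.
The most general single-machine problem of this form is the General Scheduling
Problem (GSP) of Bansal and Pruhs~\cite{BP}. Each job $j$ has a processing time
$p_j$, a release date, and its own non-decreasing cost function $f_j$. We look
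for a preemptive schedule whose completion times $C_j$ minimize
$\sum_j f_j(C_j)$. This paper is about uniform release dates, that is, about
$1||\sum f_j$. This case includes total weighted tardiness and is strongly
$\mathsf{NP}$-hard~\cite{Lawler}. The best known polynomial time algorithm has
ratio $4+\epsilon$~\cite{CMSV}.

Much of the difficulty is already present in a special case, the covering version
of Unsplittable Flow on a Path (UFP-cover). Here the edges of a path have demands,
and each task has a subpath, a size, and a cost. We want a cheapest set of tasks
such that on every edge the selected sizes add up to at least the demand. The
problem also models offline general caching. Its best known ratio in polynomial
time is the factor $4$ of Bar-Noy et al.~\cite{BBFNS}; see also~\cite{CW}.

More is known in quasi-polynomial time. H\"ohn, Mestre, and Wiese~\cite{HMW} gave
a QPTAS for UFP-cover with quasi-polynomially bounded sizes. They derived from it
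an $(e+\epsilon)$-approximation for GSP with uniform release dates, and they asked
for a (Q)PTAS. Antoniadis et al.~\cite{AHMVW} found a QPTAS for quasi-polynomially
bounded input numbers. To our knowledge, no ratio below $4$ was known in polynomial
time for either problem.

\subsubsection{Our Contribution.}

We give a PTAS for UFP-cover and for GSP with uniform release dates
(Theorem~\ref{thm:main}). Sizes and costs may be arbitrary numbers in binary. This
improves the approximation ratios of~\cite{BBFNS,CMSV} to $1+\epsilon$, and it
removes the quasi-polynomial running time and the bounds on the input
from~\cite{HMW,AHMVW}. By strong $\mathsf{NP}$-hardness, the scheduling problem has
no FPTAS unless $\mathsf{P}=\mathsf{NP}$.

Like the known schemes, we cut the path at an edge and recurse on both sides.
Those schemes pass polylogarithmically many bits to each subproblem, and we have to
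make do with $O(\log n)$. Three steps achieve this. First, we buy a few additional
tasks. They create slack on some edges, and afterwards the selected tasks on an
edge that are large compared to its slack can be specified \emph{exactly} with
$O(\log n)$ bits. Second, we use Brouwer's theorem to put prices on the edges. The
prices predict what happens to the small tasks, except for a set whose total size
is proportional to the slack. The algorithm never computes the prices; they only
show that a suitable sequence of subproblems exists. Third, we store the profile of
the exceptions in a quantile sketch. The sketch would grow with each cut, but we
choose the cuts so that they halve it again.

\subsubsection{Related Work.}

For GSP with arbitrary release dates, there is a polynomial time
$O(\log\log P)$-approximation~\cite{BP}, where $P$ is the range of the processing
times. Armbruster, Rohwedder, and Wiese~\cite{ARW25} recently obtained a
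quasi-polynomial $(2+\epsilon)$-approximation for bounded processing times, and a
QPTAS for weighted tardiness. Our result does not cover that setting. PTASs are
known for weighted flow time~\cite{ARW23} and, without release dates, for
objectives $\sum_j w_j g(C_j)$ with one common function $g$~\cite{MV}. Cristi and
Wiese~\cite{CW} study UFP-cover under resource augmentation. The packing version of
UFP has a QPTAS~\cite{BCES} and a PTAS~\cite{GMW}. These do not carry over to
covering, since passing to the complement of a solution does not preserve
approximation ratios.

We use several ideas from earlier work. The recursion over cut edges goes back
to~\cite{BCES}. From~\cite{HMW} we take the alternative that either unused tasks
provide slack or all candidates are already selected. Measuring tasks against the
slack of an edge is a central idea in the work on the packing
version~\cite{GMWZ,GMW}. Our preprocessing follows~\cite{AHMVW}, and our rounding is
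a form of grouping and scaling~\cite{KS}. Bounding the states of a dynamic program
by a cheap encoding of a sequence of logarithmic length appears in~\cite{BGK}. The
sketch is the q-digest~\cite{SBAS}, in the eager form of Gupta, Singhal, and
Wu~\cite{GSW}. Apart from Brouwer's theorem and standard facts on linear programs
and flows, the only result that we use without proof is an integrality gap bound
from~\cite{CGK}.

\section{Covering with Prefixes}\label{sec:prefix}

In this section, we define a covering problem that contains both of our problems,
and we collect some tools for it. Fix a rational $\epsilon\in(0,1]$. All input
numbers are non-negative integers, except that costs may be infinite. We assume
that cost functions can be evaluated in polynomial time.

We identify the edges of the path with $1,\dots,M$ and use interval notation for
sets of edges. In \emph{prefix cover}, edge $e$ has a demand $u_e$. Task $i$ has an
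interval $P_i=[s_i,t_i]$, a size $p_i\ge1$, and a cost function $c_i$ that is
non-decreasing on $P_i$ and zero elsewhere. A solution gives each task a \emph{due
date} $d_i\in[s_i-1,t_i]$. The task then covers $[s_i,d_i]$ and costs $c_i(d_i)$.
Every edge $e$ must be covered by tasks of total size at least $u_e$. We write
$\bar p=\sum_i p_i$.

UFP-cover is the case that each $c_i$ is constant on $P_i$. For GSP, take the time
slots $1,\dots,\bar p$ as edges, with demands $u_t=\bar p-t+1$, and give job $j$ the
whole path and the cost function $f_j$. The covering constraints say that the jobs
due by any time $t$ have total size at most $t$. This holds exactly if the earliest
due date order meets all due dates. The path is exponentially long, but the next
lemma compresses it.

If $M=2^L$, the \emph{dyadic intervals} $[k2^\ell+1,(k+1)2^\ell]$ of the path form a
binary tree with $L+1$ levels. Let $n$ be the number of tasks or jobs in the input,
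and let $\Gamma=2^{\lceil1/\epsilon\rceil}$.

\begin{lemma}\label{lem:normal}
At a loss of $1+O(\epsilon)$, we can assume the following.
\begin{itemize}
\item $M=2^L$ is polynomial in $n\Gamma/\epsilon$, and there are at most $M$ tasks.
\item Each task has a \emph{weight} $w_i\in\{1,2,4,\dots,M\}$ such that
$w_i/\Gamma\le c_i(e)\le w_i$ for all $e\in P_i$.
\item Each $P_i$ is partitioned into at most $r=O(1/\epsilon^2)$ \emph{segments}.
Each segment is a prefix or a suffix of a dyadic interval, and $c_i$ is constant
on it.
\end{itemize}
\end{lemma}

All omitted proofs are in the appendix. From now on, $O(\cdot)$ may hide factors
that depend on $\epsilon$.

It is convenient to let tasks cover edges fractionally and with interruptions. A
\emph{selection} is a vector $x$ with entries $x_{i,e}\in[0,1]$, where $x_{i,e}=0$
for $e\notin P_i$. Its profile and its cost are
\[
p(x,e)=\sum_i p_i\,x_{i,e},\qquad
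c(x)=\sum_i\sum_e c_i(e)\,(x_{i,e}-x_{i,e+1})^+ .
\]
The cost is convex and subadditive. A solution is an integral selection of the
same cost. Conversely, given an integral selection, we let $d_i$ be the last edge
with $x_{i,e}=1$, or $s_i-1$ if there is none. This does not increase the cost or
decrease the profile. Selections can be viewed as circulations, which gives a
rounding procedure.

\begin{lemma}\label{lem:flow}
Given a selection $x$ and a partition of the tasks into classes, we can compute in
polynomial time an integral selection $X$ with $c(X)\le c(x)$ such that
\begin{itemize}
\item $X_{i,e}=x_{i,e}$ if $x_{i,e}$ is integral,
\item $X_{i,e}=X_{i,e+1}$ if $x_{i,e}=x_{i,e+1}$, and
\item $|\sum_{i\in\mathcal C}(X_{i,e}-x_{i,e})|<1$ for each class $\mathcal C$ and
each edge $e$.
\end{itemize}
\end{lemma}

With classes of nearly equal size, the loss on an edge is proportional to the
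largest size of a task that is fractional there.

\begin{lemma}\label{lem:round}
Let $x$ be a selection and let $\sigma(e)>0$ be numbers such that
$p(x,e)\ge u_e-\frac12+\frac2\epsilon\sigma(e)$ for all $e$, and $x_{i,e}$ is
integral whenever $p_i>\sigma(e)$. Then we can compute in polynomial time a feasible
solution of cost at most $(1+\epsilon)c(x)$.
\end{lemma}

We say that an object has a \emph{short description} if a fixed polynomial time
procedure computes it from the instance, from parameters that we name explicitly,
and from $O(L)$ further bits. For given parameters, all such objects can be
enumerated in polynomial time. Naming an edge or a task takes $L$ bits, so we can
afford only $O(1)$ arbitrary ones. We can afford more if they are arranged well. A
\emph{subtree} is a set of dyadic intervals that contains the parent of each of its
members other than the root. Its \emph{anchors} are the endpoints of its members
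and the neighbors of these endpoints. A subtree with $k$ members is determined by
$2k$ bits. A monotone sequence of $k$ entries from a sorted list of length $k'$ is
determined by $k+k'$ bits.

\begin{proposition}\label{prop:short}
Consider a monotone sequence of $O(L)$ values, each of which is $\pm\infty$ or an
anchor of one common subtree with $O(L)$ members. This sequence has a short
description.
\end{proposition}

\section{A Structured Near-Optimal Solution}\label{sec:structure}

In this section, we extend an optimal solution in two steps, one for the large and
one for the small tasks. Both steps belong to the analysis only. Let
$N=\lceil60+4/\epsilon\rceil$.

\subsection{Large Tasks}

Each segment used by the solution gets a small budget for buying unused segments.
It spreads this budget evenly over $O(L)$ versions of itself, obtained by rounding
its ends inwards to coarser and coarser dyadic grids. For each version it tries to
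buy a cover whose smallest size is as large as possible.

Now fix an edge $e$ and a size $\theta$. If many versions that contain $e$ can
afford a cover by sizes above $\theta$, then together they pay for slack $\theta$ on
$e$. Otherwise, almost every used segment through $e$ has a version that cannot be
covered cheaply. Such a version certifies that \emph{all} cheap and large segments
containing it are in use. Each affordable version adds at most one member to the
subtree that holds these certificates, so Proposition~\ref{prop:short} applies.
Repeating the purchase $N$ times gives the following lemma.

\begin{lemma}\label{lem:large}
There are a solution $x^1$ with $c(x^1)\le(1+\epsilon)\OPT$ and numbers
$\theta_e\in[0,\bar p]$ such that for every edge $e$
\begin{itemize}
\item $p(x^1,e)\ge u_e+N\theta_e$, and
\item for every $\theta\ge\theta_e$, the set $\{i:x^1_{i,e}=1,\ p_i>\theta\}$ has a
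short description, given $e$ and $\theta$.
\end{itemize}
\end{lemma}

From now on, $d_i$ denotes the due date of task $i$ in $x^1$.

\subsection{Small Tasks}

Let $\rho_i$ be the power of two with $w_i/p_i\le\rho_i<2w_i/p_i$. We will give each
edge a \emph{price} $y_e\ge0$ and a \emph{scale} $\sigma(e)$, which is a power of two
in $[\frac1{2N},4\bar p]$. Write $y(I)=\sum_{e\in I}y_e$. For edges $e,f$ let
\[
\dist(e,f)=
\begin{cases}
y([e,f))&\text{if }e<f,\\
y((f,e])&\text{if }e>f,\\
y_e&\text{if }e=f.
\end{cases}
\]
For an interval $I\not\ni e$, let $\dist(e,I)$ be the distance from $e$ to the
closest edge of $I$. We need two notions.
\begin{itemize}
\item Task $i$ is \emph{near} $e$ if $d_i\ge s_i$ and
$\min\{\dist(e,s_i),\dist(e,d_i)\}\le2\rho_i$.
\item A dyadic interval $I\not\ni e$ is \emph{visible} from $e$ if
$\sigma(f)\ge\sigma(e)$ for all $f\in I$, and $\dist(e,I)\le\rho_i<y(I)$ for some
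task $i$.
\end{itemize}

We buy an unused stretch of a small task whenever the prices along it pay for it.
This makes the behavior of a small task predictable, except close to its start and
its due date. So we want few tasks near each edge. We also want few visible
intervals, because they will encode the predictions. If an edge violates one of
these wishes, we raise its price. This either moves other objects further away or
triggers purchases, which increase the scale of the edge. At a fixed point of this
process, the purchases can be charged to the tasks near the edges of positive price.

\begin{lemma}\label{lem:small}
There are prices, scales, and an integral selection $z$ with $z_{i,e}=0$ for
$e\le d_i$, such that $x^*=x^1+z$ satisfies $c(x^*)\le(1+\epsilon)c(x^1)$ and the
following holds for every edge $e$.
\begin{enumerate}
\item[(a)] $p(x^*,e)\ge u_e-\frac12+(26+\frac2\epsilon)\sigma(e)$.
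\item[(b)] The set $\{i:x^*_{i,e}=1,\ p_i>\sigma(e)\}$ has a short description, given
$e$ and $\sigma(e)$.
\item[(c)] The tasks that are near $e$ or have $z_{i,e}=1$ have total size
$O(\sigma(e))$.
\item[(d)] Only $O(L)$ intervals are visible from $e$.
\end{enumerate}
Moreover, for every task $i$:
\begin{enumerate}
\item[(e)] If $J\subseteq(d_i,t_i]$ is an interval with $\sigma(f)\ge p_i$ for all
$f\in J$, then $z_{i,\cdot}$ is constant on $J$. The constant is $1$ if $y(J)>\rho_i$.
\end{enumerate}
\end{lemma}

\section{PTAS for UFP-Cover and GSP}\label{sec:ptas}

In this section, we present a dynamic program that works with any family of states.
Subsequently, we show that polynomially many states suffice for it to follow $x^*$.

\subsection{Formal Description of the Algorithm}

Add dummy edges $0$ and $M+1$ that no task uses. A \emph{state} consists of
\begin{itemize}
\item a \emph{cell} $(a,b)$ with $0\le a<b\le M+1$, and a scale $s$,
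\item a set $U$ of \emph{open} tasks,
\item sets $A,B\subseteq U$ of tasks whose intervals contain $a$ and $b$,
respectively, and
\item a function $g$ on the edges of the cell.
\end{itemize}
The open tasks are those whose entries in the cell are still to be chosen. Their
boundary entries are already fixed to $x_{i,a}=\one[i\in A]$ and
$x_{i,b}=\one[i\in B]$. The function $g$ is a lower bound on what the other tasks
cover. The \emph{root state} has the cell $(0,M+1)$, the smallest scale, all tasks
open, $A=B=\emptyset$, and $g=0$.

If $b=a+1$, the \emph{value} of the state is $\sum_{i\in A\setminus B}c_i(a)$.
Otherwise we try all \emph{transitions}. A transition consists of a \emph{cut}
$m\in(a,b)$ and two child states with cells $(a,m)$ and $(m,b)$. The children have a
common scale $s'\ge s$, open sets $U_1,U_2\subseteq U$, and functions $g_1,g_2$.
Whenever two of the three states fix the same entry, they must agree. Moreover, each
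task $i\in U$ with $p_i>s'$ must lie in $U_1$ if $P_i$ meets $[a,m]$, and in $U_2$ if
$P_i$ meets $[m,b]$. The \emph{cost} of the transition is the optimum of the
following linear program:
\begin{align}
\min\ \sum_{i\in U\setminus U_1}\sum_{e=a}^{m-1}c_i(e)(x_{i,e}-x_{i,e+1})^+
&+\sum_{i\in U\setminus U_2}\sum_{e=m}^{b-1}c_i(e)(x_{i,e}-x_{i,e+1})^+\notag\\
g(e)+\sum_{i\in U\setminus U_1}p_ix_{i,e}&\ge g_1(e)\qquad\forall e\in(a,m)
\label{eq:left}\\
g(e)+\sum_{i\in U\setminus U_2}p_ix_{i,e}&\ge g_2(e)\qquad\forall e\in(m,b)
\label{eq:right}\\
g(m)+\sum_{i\in U}p_ix_{i,m}&\ge u_m-\tfrac12+\tfrac2\epsilon s'.\label{eq:cut}
\end{align}
Entries fixed by one of the three states are constants. The remaining entries are
variables in $[0,1]$, and they are zero outside $P_i$. The value of the state is the
minimum, over all transitions, of the cost of the transition plus the values of its
two children. Infeasible transitions have infinite cost.

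Unrolling the recursion fixes every entry of a selection once, and
Lemma~\ref{lem:round} applies to the result.

\begin{lemma}\label{lem:sound}
Given any family of states that contains the root state, we can compute the value
$v$ of the root in time polynomial in the size of the family and the input. If
$v<\infty$, we also obtain a feasible solution of cost at most $(1+\epsilon)v$.
\end{lemma}

\subsection{Polynomially Many States Suffice}

We now construct states that follow $x^*$, using the prices and scales from
Lemma~\ref{lem:small}. The dummy edges get the smallest scale. We always cut a cell
at an edge of minimum scale; which one is decided in Lemma~\ref{lem:sketch}. Hence
every cell $(a,b)$ satisfies
\begin{equation}\label{eq:order}
\max\{\sigma(a),\sigma(b)\}\le\sigma(e)\qquad\text{for all }e\in(a,b).
\end{equation}
The left-hand side is the scale of the last cut. It is the scale $s$ of our state.

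For $\rho>0$, partition the path into \emph{$\rho$-blocks}. These are the maximal
dyadic intervals of price at most $\rho$ and the single edges of price above $\rho$.
For an edge $m$, take the first edge $f\ge m$ with $y([m,f])>\rho$, and let
$\beta(m,\rho)$ be the last edge of the $\rho$-block of $f$. If there is no such $f$,
let $\beta(m,\rho)=\infty$. Define $\alpha(m,\rho)$ symmetrically towards the left,
with $-\infty$ in place of $\infty$. Then
\begin{equation}\label{eq:beta}
\begin{aligned}
y([m,e])&>\rho&&\text{for all edges }e\ge\beta(m,\rho),\\
y([m,e])&\le2\rho&&\text{for all edges }e\text{ with }m\le e<\beta(m,\rho),
\end{aligned}
\end{equation}
and symmetrically for $\alpha$. Both $\alpha$ and $\beta$ are non-decreasing in $m$.
They are also monotone in $\rho$, since the blocks get coarser as $\rho$ grows.

Task $i$ is \emph{small at $m$} if $m\in P_i$ and $p_i\le\sigma(m)$. It is \emph{tiny
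at $m$} if even $p_i\le\sigma(m)/M$. For a tiny task put $\alpha_i(m)=-\infty$ and
$\beta_i(m)=\infty$. For any other small task put $\alpha_i(m)=\alpha(m,\rho_i)$ and
$\beta_i(m)=\beta(m,\rho_i)$.

Consider a cell $(a,b)$. A task is \emph{settled} if
\begin{itemize}
\item it is small at $b$, or
\item it is small at $a$ and $\beta_i(a)>\min\{t_i,b-1\}$.
\end{itemize}
Let $U$ consist of the tasks that meet $[a,b]$ and are not settled, and let $A$ and
$B$ agree with $x^*$. So a task that is small at a cut stays open only on the right
of the cut, and only if its continuation there is expensive enough to guarantee
that $x^*$ uses it at the cut.

On the cell, the settled tasks have the profile
$G(e)=\sum_{i\notin U}p_ix^*_{i,e}$. The prices predict that the tasks in
\[
D=\{i: i\text{ is small at }b\text{ and }a<s_i\le\alpha_i(b)\}
\]
are used from their start. Let $E(e)=\sum_{i\in D}p_i\one[e\in P_i]$ be the predicted
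profile, and let $H=G-E$ be the error of the prediction. At the root, $H=0$. The
\emph{variation} of a function $h$ on a cell is $\sum_e|h(e+1)-h(e)|$, summed over
consecutive edges of the cell.

\begin{lemma}\label{lem:cells}
Let a cell be cut at $m$, and let primes refer to one of its children $(a',b')$.
\begin{enumerate}
\item[(a)] $U'\subseteq U$, and $U'$ contains each task of $U$ that meets $[a',b']$
and has size above $\sigma(m)$.
\item[(b)] $U'$, $A'$, $B'$, and $E'$ have short descriptions, given $a'$, $b'$,
$\sigma(a')$, and $\sigma(b')$.
\item[(c)] On the child, $|H'|\le M\sigma(m)$, and $H'-H$ has variation
$O(\sigma(m))$.
\end{enumerate}
\end{lemma}

It remains to keep track of $H$. At each cut, we round the change of $H$ to $O(L)$
steps of height $\sigma(m)/(L+1)$. We cannot afford the exact positions of these
steps. Instead, we move each step to the boundary of the largest dyadic interval
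around it that holds no step yet. The occupied intervals form a subtree, and each
edge lies in only $L+1$ dyadic intervals, so the error is small. Cutting near the
median of the steps keeps their number at $O(L)$.

\begin{lemma}\label{lem:sketch}
We can choose the cuts and a function $\tilde H$ on each cell, with $\tilde H=0$ at the
root, such that the following holds on each child of a cell that is cut at $m$.
\begin{enumerate}
\item[(a)] $H'-26\sigma(m)\le\tilde H'\le\tilde H+H'-H$.
\item[(b)] $\tilde H'$ has a short description, given the child cell and $\sigma(m)$.
\end{enumerate}
\end{lemma}

We complete our states by $g=E+\tilde H$. By Lemma~\ref{lem:cells}(a)
and~\eqref{eq:order}, each cut yields a transition with $s'=\sigma(m)$. We claim that
$x^*$ is feasible for its linear program. On each child, Lemma~\ref{lem:sketch}(a)
gives
\[
g'\le E'+\tilde H+H'-H=g+G'-G=g+\sum_{i\in U\setminus U'}p_ix^*_{i,\cdot}\,,
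\]
which is \eqref{eq:left} or \eqref{eq:right}. The same lemma, applied to the previous
cut, gives $g(m)\ge G(m)-26\sigma(m)$; at the root this is trivial. Hence
\eqref{eq:cut} follows from Lemma~\ref{lem:small}(a). Each term of $c(x^*)$ is paid
once along the recursion. So in any family that contains our states, the root has
value at most $c(x^*)\le(1+\epsilon)^2\OPT$.

The algorithm generates such a family as follows. It enumerates $a$, $b$, the two
scales $\sigma(a)$ and $\sigma(b)$, and all strings of $O(L)$ bits. It runs the
decoding procedures of Lemmas~\ref{lem:cells}(b) and~\ref{lem:sketch}(b) and keeps
every outcome that is a state. There are $O(\log\bar p)$ possible scales, so the family
has polynomial size. All constants hidden in the bit counts are at most $\Gamma$ times
a polynomial in $1/\epsilon$. We apply Lemmas~\ref{lem:sound} and~\ref{lem:normal} and
rescale $\epsilon$.

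\begin{theorem}\label{thm:main}
For any $\epsilon>0$ there is a deterministic polynomial time
$(1+\epsilon)$-approximation algorithm for UFP-cover and for GSP with uniform release
dates. Its running time is $n^{2^{O(1/\epsilon)}}$ times a polynomial in the length of
the input.
\end{theorem}

\newpage
\appendix
\noindent\textbf{\Large Appendix}

\section{Omitted proofs from Section~\ref{sec:prefix}}

\proofof{lem:normal}
If $\OPT=0$, it is optimal to give each task its last due date of cost zero. Otherwise
we try all of the polynomially many powers of two $\hat c$ that could satisfy
$\OPT\le\hat c<2\OPT$.

Remove from each $P_i$ the suffix on which $c_i>\hat c$. Select the prefix on which
$c_i\le\epsilon\hat c/n$ in advance, remove it from $P_i$, and lower the demands
accordingly. This costs at most $2\epsilon\OPT$ in total. Scale the costs so that
$\epsilon\hat c/n=1$, and round them up to powers of $1+\epsilon$. They now lie in
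$(1,2n/\epsilon]$, and the edges where they change can be found by binary search.
Contract each maximal stretch without any such change, and without the start or end of
a task or of a removed prefix, to one edge with the largest demand of the stretch. This
leaves polynomially many edges.

Let $q=\lceil1/\epsilon\rceil$ and try each offset $o\in\{0,\dots,q-1\}$. For each
number $w=2^{o+kq}$ with $k\in\mathbb Z$, turn the part of $P_i$ on which
$w/\Gamma<c_i\le w$ into a task of its own, provided that it is non-empty. This task has
weight $w$, size $p_i$, and the same costs as before. A solution of the new instance
gives a solution of the old one, at no larger cost, by taking the latest used part of
each task. Conversely, a due date of cost $f$ is simulated by also selecting all earlier
parts in full. Their weights are distinct numbers $2^{o+kq}<f$. Each power of two occurs
for exactly one offset, so they cost at most $2f/q\le2\epsilon f$ on average over $o$.
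Hence some offset loses a factor of at most $1+2\epsilon$.

Pad the path with edges of demand zero until $M\ge2$ is a power of two that is at least
the number of tasks and the largest weight. Each task has $O(\log_{1+\epsilon}\Gamma)$
stretches of constant cost. Split each stretch with more than one edge in the middle of
the smallest dyadic interval that contains it. This gives the segments.\qed

\proofof{lem:flow}
We treat each class separately. For $e=0,\dots,M$, create a node $v_e$ and a node $(i,e)$
for each task $i$ of the class. An arc from $(i,e-1)$ to $(i,e)$ carries $x_{i,e}$, and an
arc from $v_e$ to $v_{e-1}$ carries $\sum_ix_{i,e}$. If $x_{i,e}>x_{i,e+1}$, an arc from
$(i,e)$ to $v_e$ with cost $c_i(e)$ carries the difference. If $x_{i,e}<x_{i,e+1}$, an
arc in the opposite direction does so. All arcs without a stated cost are free.

This is a circulation whose cost is the cost of the class in $x$. Bound each arc by the
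floor and the ceiling of its flow, and compute an integral circulation of minimum cost.
Let $X_{i,e}$ be its flow into $(i,e)$ from $(i,e-1)$. By flow conservation, the arc from
$v_e$ to $v_{e-1}$ carries $\sum_iX_{i,e}$, and the circulation costs as much as the class
does in $X$. All claims follow.\qed

\proofof{lem:round}
Let $x'_{i,e}=\min\{1,(1+\epsilon)x_{i,e}\}$. The map applied to the entries is monotone
and $(1+\epsilon)$-Lipschitz, so $c(x')\le(1+\epsilon)c(x)$. Apply Lemma~\ref{lem:flow} to
$x'$, where class $k$ consists of the sizes in $[(1+\epsilon)^k,(1+\epsilon)^{k+1})$.

Fix an edge $e$ and a class $k$, and let $F$ be the tasks of the class with
$0<x'_{i,e}<1$. The other tasks of the class have $X_{i,e}\ge x_{i,e}$, and
\[
\sum_{i\in F}p_iX_{i,e}\ge(1+\epsilon)^k\Big((1+\epsilon)\sum_{i\in F}x_{i,e}-1\Big)
\ge\sum_{i\in F}p_ix_{i,e}-(1+\epsilon)^k .
\]
If $F\neq\emptyset$ then $(1+\epsilon)^k\le\sigma(e)$. So all classes together lose at most
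$\frac{1+\epsilon}\epsilon\sigma(e)\le\frac2\epsilon\sigma(e)$. Thus
$p(X,e)\ge u_e-\frac12$, and $p(X,e)\ge u_e$ by integrality.\qed

\section{Omitted proofs from Section~\ref{sec:structure}}

We use the following bound for priority line cover.

\begin{theorem}[{\cite[Theorem~3 of the full version]{CGK}}]\label{thm:cgk}
Consider intervals on a path, each with a size and a non-negative weight, and a number
$\lambda_e\ge0$ for each edge. Suppose that a fractional choice of intervals covers each
edge $e$ with $\lambda_e>0$ to an extent of at least $1$ by intervals of size at least
$\lambda_e$. Then there is an integral such choice of at most twice the weight.
\end{theorem}

\proofof{lem:large}
We start with an optimal solution whose due dates lie at the ends of segments, and we
extend it in $N$ rounds. A segment has the size and the weight of its task. Let
$\Lambda=\lceil8Nr\Gamma/\epsilon\rceil$ and $k=\Lambda(2L+1)$.

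\smallskip\noindent\emph{One round.}
Let $\mathcal O$ be the set of segments used by the current solution. For
$S\in\mathcal O$ and $\ell\in\{1,\dots,L\}$, let $S_\ell$ be the union of the dyadic
intervals of length $2^\ell$ inside $S$. For $\ell\in\{-L,\dots,0\}$ let $S_\ell=S$. If
$S_\ell\ne\emptyset$, let $h(S,\ell)$ be the largest $h$ such that $S_\ell$ can be covered
by unused segments that have size at least $h$ and total weight at most $2w(S)$. Fix such
a cover. If there is none, let $h(S,\ell)=0$.

Let $\lambda_e$ be the $k$-th largest of the values $h(S,\ell)$ with $e\in S_\ell$, or $0$
if there are fewer than $k$ of them. Taking each fixed cover to an extent of $1/k$
satisfies the assumption of Theorem~\ref{thm:cgk}, with weight at most
$2w(\mathcal O)/\Lambda$. So there is a set of unused segments of weight at most
$4w(\mathcal O)/\Lambda$ that covers each $e$ with $\lambda_e>0$ by a segment of size at
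least $\lambda_e$. We extend the due dates until these segments are used.

This increases the cost by at most the weight of the set. Since $w(\mathcal O)$ is at most
$r\Gamma$ times the current cost, the cost grows by a factor of at most $1+\epsilon/(2N)$.
All rounds together lose a factor of at most $1+\epsilon$.

\smallskip\noindent\emph{Describing the solution before a round.}
Fix $e$ and $\theta\ge\lambda_e$. We show that the set of segments in $\mathcal O$ that
contain $e$ and have size above $\theta$ has a short description.

For an interval $J$, let $\pi(J)$ be the minimum weight of a cover of $J$ by unused
segments of size above $\theta$, or $\infty$ if there is none. Call a pair $(S,\ell)$
\emph{affordable} if $e\in S_\ell$ and $\pi(S_\ell)\le2w(S)$. An affordable pair has
$h(S,\ell)>\lambda_e$, so there are fewer than $k$ of them. If $(S,0)$ is affordable, then
$S$ has at least $L+1$ affordable pairs. So there are fewer than $2\Lambda$ such segments,
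and we list them explicitly.

Start a subtree with the dyadic intervals that contain $e$ and their children. Consider an
unlisted segment $S\in\mathcal O$ that contains $e$. Let $\ell\ge0$ be the largest index
such that $e\in S_\ell$ and $(S,\ell)$ is not affordable. We make both ends of $S_\ell$
anchors.

If $S$ is dyadic, then $S_\ell=S$ is already a member. Otherwise, by symmetry, let $S$ be a
proper prefix of a dyadic interval $I^*$, which is a member. Let $I_j$ be the dyadic
interval of length $2^j$ that contains the first edge after $S$. For $2^j\le|I^*|$, the set
$S_j$ consists of the edges of $I^*$ before $I_j$. Hence $e\in S_j$ if and only if
$e\notin I_j$. We add $I_\ell$ and its ancestors to the subtree. If some $I_j$ with
$j\ge\ell$ was not in the initial subtree, then $e\notin I_{j+1}$, and so $(S,j+1)$ is
affordable by the choice of $\ell$. Thus all segments together add fewer than $k$ members,
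and the subtree has $O(L)$ members.

For each $w\in\{1,2,4,\dots,M\}$, let $f_w^+$ be the first anchor $f\ge e$ with
$\pi([e,f])>w$. Let $f_w^-$ be the last anchor $f\le e$ with $\pi([f,e])>w$. If no such
anchor exists we use $\infty$ or $-\infty$. Both sequences are monotone in $w$, so they
have short descriptions by Proposition~\ref{prop:short}.

Now let $S\ni e$ be any segment of weight $w$ and size above $\theta$. If $S$ contains
$f_w^+$ or $f_w^-$, then $S\in\mathcal O$, since otherwise $S$ alone would be a cover of
weight $w$. Conversely, let $S\in\mathcal O$ be unlisted, and let $S_\ell=[f,f']$ be as
above. Then $\pi([f,e])+\pi([e,f'])\ge\pi(S_\ell)>2w$. So one of the two terms exceeds $w$,
and $S$ contains $f_w^-$ or $f_w^+$. Hence the two sequences and the list determine the set.

\smallskip\noindent\emph{All rounds.}
Let $x^1$ be the final solution. Consider the tasks that cover $e$ in $x^1$ but not in the
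initial solution. Let $\theta_e$ be their $N$-th largest size, or $0$ if there are fewer
than $N$ of them. Then $p(x^1,e)\ge u_e+N\theta_e$.

Fewer than $N$ of these tasks are larger than $\theta_e$, and each round with
$\lambda_e>\theta_e$ adds one. So some round has $\lambda_e\le\theta_e$. For
$\theta\ge\theta_e$, we describe the tasks of size above $\theta$ that cover $e$ before this
round. We then list the fewer than $N$ such tasks that are added afterwards.\qed

\proofof{lem:small}
Let $\tau^0_e=2\theta_e+1/N$, $Y=c(x^1)+1$, and $K=16+96N\Gamma/\epsilon$. By
Lemma~\ref{lem:large},
\begin{equation}\label{eq:slack1}
p(x^1,e)\ge u_e-\tfrac12+\tfrac N2\tau^0_e .
\end{equation}
We define a continuous map on the box of all pairs $(\tau,y)$ with
$\tau_e\in[\tau^0_e,\tau^0_e+\bar p/N]$ and $y_e\in[0,Y]$.

\smallskip\noindent\emph{Purchases.}
Draw $\xi\in[1,2]$ and $\zeta\in[\frac12,1]$ independently and uniformly. A \emph{run} of
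task $i$ is a maximal interval $J\subseteq(d_i,t_i]$ with $p_i\le\xi\tau_f$ for all
$f\in J$. We buy the run if $p_i\,y(J)\ge\zeta w_i$. Let $\bar z_{i,e}$ be the probability
that $e$ lies in a bought run of $i$.

Fix $(\tau,y)$. Apart from finitely many values of $\xi$ and of $\zeta$, none of the above
comparisons is a tie, and so the set of bought runs is constant in a neighborhood of
$(\tau,y)$. By dominated convergence, $\bar z$ is continuous in $(\tau,y)$. A bought run
costs at most $w_i\le2p_i\,y(J)$. Since the cost is convex,
\begin{equation}\label{eq:zcost}
c(\bar z)\le2\sum_ey_e\,p(\bar z,e).
\end{equation}

\noindent\emph{Counting near tasks and visible intervals.}
Write $\langle t\rangle=\min\{1,\max\{0,t\}\}$ and $\rho_{\min}=\min_i\rho_i$. Define
\begin{align*}
V_e&=\sum_{i:\,d_i\ge s_i}p_i\sum_{f\in\{s_i,d_i\}}
\Big\langle2-\frac{\dist(e,f)}{2\rho_i}\Big\rangle,\\
T_e&=\sum_{\text{dyadic }I\not\ni e}
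\Big\langle\frac{2y(I)-\dist(e,I)}{\rho_{\min}}\Big\rangle
\Big\langle\frac{4\min_{f\in I}\tau_f}{\tau_e}-1\Big\rangle,\\
\kappa_e&=V_e/\tau_e+T_e/(L+1).
\end{align*}
These functions are continuous. Let $W=\sum_ey_e\tau_e$.

For any edge $f$ and any $t\ge0$, the edges $e$ with $\dist(e,f)\le t$ have total price at
most $3t$: at most $t$ on each side of $f$, and at most $t$ on $f$ itself. A term of $V_e$
is positive only if $\dist(e,f)<4\rho_i$. Hence
\[
\sum_ey_eV_e\le\sum_{i:\,d_i\ge s_i}24\,p_i\rho_i\le48\sum_{i:\,d_i\ge s_i}w_i
\le48\Gamma c(x^1).
\]
Similarly, the edges $e$ to whose $T_e$ an interval $I$ contributes have total price at most
$4y(I)$, and they satisfy $\tau_e\le4\min_{f\in I}\tau_f$. Each edge lies in $L+1$ dyadic
intervals, so
\[
\sum_ey_e\tau_eT_e\le\sum_I16\sum_{f\in I}y_f\tau_f=16(L+1)W .
\]
Together,
\begin{equation}\label{eq:average}
\sum_ey_e\tau_e\kappa_e\le48\Gamma c(x^1)+16W .
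\end{equation}

\noindent\emph{The fixed point.}
The map
\[
\tau_e\mapsto\tau^0_e+p(\bar z,e)/N,\qquad
y_e\mapsto\min\{Y,\max\{0,y_e+\kappa_e-K\}\}
\]
is continuous and sends the box to itself. By Brouwer's theorem it has a fixed point
$(\tau,y)$. There, $y_e>0$ implies $\kappa_e\ge K$, and $y_e<Y$ implies $\kappa_e\le K$.

The first implication and~\eqref{eq:average} give $KW\le48\Gamma c(x^1)+16W$, that is,
$W\le\epsilon c(x^1)/(2N)$. Since $\tau_e\ge1/N$, we get $y_e\le NW<Y$. So $\kappa_e\le K$
for \emph{every} edge. Moreover, $p(\bar z,e)\le N\tau_e$, and so \eqref{eq:zcost} gives
$c(\bar z)\le2NW\le\epsilon c(x^1)$.

Let $\sigma(e)$ be the largest power of two that is at most $\tau_e$. It lies in
$[\frac1{2N},4\bar p]$, and $\sigma(e)>\tau_e/2>\theta_e$. Obtain $z$ from $\bar z$ by
Lemma~\ref{lem:flow}, with the size classes $[2^k,2^{k+1})$. Then $z_{i,e}=0$ for $e\le d_i$,
and $c(x^*)\le c(x^1)+c(\bar z)\le(1+\epsilon)c(x^1)$. Only classes with $2^k\le2\tau_e$ have
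non-zero entries on $e$, and these numbers $2^k$ sum to less than $4\tau_e$. Therefore
\begin{equation}\label{eq:zprofile}
\tfrac12p(\bar z,e)-4\tau_e\le p(z,e)\le2p(\bar z,e)+8\tau_e\le(4N+16)\sigma(e).
\end{equation}

\noindent\emph{The five properties.}
By \eqref{eq:slack1}, \eqref{eq:zprofile}, and $p(\bar z,e)=N(\tau_e-\tau^0_e)$, we have
$p(x^*,e)\ge u_e-\frac12+(\frac N2-4)\tau_e$. This gives (a), by the choice of $N$.

For (b), apply Lemma~\ref{lem:large} with $\theta=\sigma(e)$. Then list the tasks with
$z_{i,e}=1$ and $p_i>\sigma(e)$. There are at most $4N+16$ of them by~\eqref{eq:zprofile}.

A task near $e$ contributes at least $p_i$ to $V_e$, and $V_e\le K\tau_e$. With
\eqref{eq:zprofile} this gives (c).

If $I$ is visible from $e$, then $2y(I)-\dist(e,I)>\rho_{\min}$ and
$\min_{f\in I}\tau_f\ge\sigma(e)>\tau_e/2$. So $I$ contributes $1$ to $T_e$, and
$T_e\le K(L+1)$. This gives (d).

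An interval $J$ as in (e) lies within a single run for every $\xi$. If $y(J)>\rho_i$, this
run is bought for every $\zeta$. So (e) holds for $\bar z$, and Lemma~\ref{lem:flow}
preserves it.\qed

\section{Omitted proofs from Section~\ref{sec:ptas}}

\proofof{lem:sound}
We compute the values in order of increasing cell length, solving one linear program per
transition. Suppose that $v<\infty$, and unroll the optimal choices. Every edge $m$ is cut
exactly once. Let $\sigma(m)$ be the scale $s'$ of that transition.

Follow the recursion from the root to the cut at an edge $e$. The open sets shrink along the
way. The entry $x_{i,e}$ is fixed in the transition where $i$ ceases to be open, or in the
transition that cuts at $e$ if $i$ is still open then. Later states that refer to this entry
agree with it. In the same way, following the recursion to the empty cell $(e,e+1)$ shows that
the term $c_i(e)(x_{i,e}-x_{i,e+1})^+$ is paid exactly once. So we obtain a selection $x$ with
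$c(x)=v$.

By \eqref{eq:left}, \eqref{eq:right}, and induction, every state in the recursion satisfies
$g(e)\le\sum_{i\notin U}p_ix_{i,e}$ on its cell. Hence \eqref{eq:cut} yields
$p(x,m)\ge u_m-\frac12+\frac2\epsilon\sigma(m)$. A fractional entry $x_{i,e}$ is a variable of
some transition with $p_i\le s'$. Scales do not decrease along the recursion, so
$p_i\le\sigma(e)$. Now Lemma~\ref{lem:round} applies.\qed

\proofof{lem:cells}
Let $(a,b)$ be the parent cell. By \eqref{eq:order}, a task that contains $m$ and is small at
$a$ or at $b$ is also small at $m$. If it is tiny at $a$ or $b$, it is also tiny at $m$. So for
such tasks $\beta_i(a)\le\beta_i(m)$ and $\alpha_i(m)\le\alpha_i(b)$, respectively.

\smallskip\noindent\emph{Part (a).}
Let $i$ be settled in the parent, and let it meet $[a',b']$. If $i$ is small at $b$, then it
is small at $b'$. If $i$ is settled because of $a$, it stays settled in the left child, where
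$b$ is replaced by $m<b$. It also stays settled in the right child, because
$\beta_i(m)\ge\beta_i(a)$. Hence $U'\subseteq U$. All tasks settled in the child have size at
most $\sigma(m)$, which gives the second claim.

\smallskip\noindent\emph{Part (b).}
To simplify notation, we prove this for an arbitrary cell $(a,b)$. The tasks that are small
but not tiny at $a$ have $\rho_i\in[1/\sigma(a),2M^2/\sigma(a)]$. So they have $O(L)$ distinct
values $\rho$. To determine $U$, it suffices to know $\beta(a,\rho)$ for these values, with
every result of at least $b$ replaced by $\infty$. This sequence is monotone.

Suppose that $\beta(a,\rho)<b$, and let $f$ be the edge from its definition. Let $I$ be a
proper ancestor of the $\rho$-block of $f$. Then $y(I)>\rho$. If $I$ contains neither $a$ nor
$b$, then it lies in the cell and starts no later than $f$, so $\dist(a,I)\le\rho$.
By~\eqref{eq:order}, $I$ is then visible from $a$. By Lemma~\ref{lem:small}(d), there are only
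$O(L)$ such ancestors over all $\rho$. Together with their children and the root, they form a
subtree that contains all the blocks in question. So Proposition~\ref{prop:short} applies.
Symmetrically, the values $\alpha_i(b)$ that exceed $a$ have a short description, and they
determine $D$ and $E$.

An open task that contains $b$ has size above $\sigma(b)$, so $B$ is given by
Lemma~\ref{lem:small}(b). The same holds for the tasks of size above $\sigma(a)$ in $A$.
Finally, we claim that every open task $i$ that is small at $a$ lies in $A$. This is clear if
$a\le d_i$. Otherwise, apply Lemma~\ref{lem:small}(e) to $J=[a,\beta_i(a)]$. This interval
lies in $(d_i,t_i]$ and in $[a,b)$, and it has price above $\rho_i$ by~\eqref{eq:beta}. So
$z_{i,a}=1$.

For part (c) we note a similar fact, valid in every cell:
\begin{equation}\label{eq:D}
i\in D\quad\Longrightarrow\quad x^*_{i,s_i}=1 .
\end{equation}
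This is clear if $d_i\ge s_i$. Otherwise, apply Lemma~\ref{lem:small}(e) to $J=[s_i,b]$, which
has price above $\rho_i$.

\smallskip\noindent\emph{Part (c).}
Both $G'$ and $E'$ take values in $[0,M\sigma(m)]$, which gives the first claim.

Call a task \emph{exceptional} if it is small at $m$ and, in addition, it is tiny at $m$, is
near $m$, or has $z_{i,m}=1$. By Lemma~\ref{lem:small}(c), the exceptional tasks have total
size $O(\sigma(m))$. On the child, task $i$ contributes
\[
h_i(e)=p_i\,\one[i\in U\setminus U']\,x^*_{i,e}
-p_i\,\big(\one[i\in D']-\one[i\in D]\big)\,\one[e\in P_i]
\]
to $H'-H$. If $i$ is small at $m$, then $x^*_{i,\cdot}$ is non-increasing on $P_i\cap(a,b)$ by
Lemma~\ref{lem:small}(e). So $h_i$ has variation at most $3p_i$. It remains to show that $h_i$
is constant unless $i$ is exceptional.

\smallskip\noindent\emph{The right child $(m,b)$.}
Here $D'\subseteq D$, and each task in $D\setminus D'$ contains the whole child. So the second
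term of $h_i$ is constant. The first term vanishes unless $i$ is small at $m$ and
$\beta_i(m)>\min\{t_i,b-1\}$. Let $i$ be such a task that is not exceptional.
\begin{itemize}
\item If $d_i<m$, then $z_{i,m}=0$ and Lemma~\ref{lem:small}(e) show that $x^*_{i,\cdot}=0$ on
the child.
\item If $m\le d_i<b$, then $d_i<\beta_i(m)$. By~\eqref{eq:beta}, task $i$ is near $m$, a
contradiction.
\item If $d_i\ge b$, then $x^*_{i,\cdot}=1$ on the child.
\end{itemize}

\noindent\emph{The left child $(a,m)$.}
We first check that $h_i$ vanishes unless $i$ is small at $m$. Tasks in $D'$ are small at $m$,
and so are the tasks in $D$ that meet the child. A task that becomes settled is either small at
$m$, or it is small at $a$ with $m\le\beta_i(a)\le t_i$. In the latter case it is again small
at $m$.

So let $i$ be small at $m$ and not exceptional, and let $J=P_i\cap(a,m]$. If $d_i\ge m$, then
$x^*_{i,\cdot}=1$ on $J$. Suppose that $d_i<m$. If $d_i\in J$, then $z_{i,m}=0$ and
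Lemma~\ref{lem:small}(e) give $y((d_i,m])\le\rho_i$. Then $i$ is near $m$, a contradiction. So
$d_i$ lies before $J$, and $x^*_{i,\cdot}=0$ on $J$ by Lemma~\ref{lem:small}(e). In both cases
$x^*_{i,\cdot}$ is constant on $J$. Three cases remain.
\begin{itemize}
\item If $s_i\le a$, then $J=(a,m]$ and $i\notin D\cup D'$. So $h_i$ is constant.
\item If $s_i>a$ and $x^*_{i,\cdot}=0$ on $J$, then $i\notin D\cup D'$ by~\eqref{eq:D}. So
$h_i=0$.
\item Let $s_i>a$ and $d_i\ge m$. Since $i$ is not near $m$, we have $y([s_i,m])>2\rho_i$. The
analogue of~\eqref{eq:beta} gives $s_i\le\alpha_i(m)$, so $i\in D'$. If $i$ is small at $b$,
then $i\notin U$, and $i\in D$ because $\alpha_i(m)\le\alpha_i(b)$. Otherwise
$i\in U\setminus U'$ and $i\notin D$. In both cases $h_i=0$.\qed
\end{itemize}

\proofof{lem:sketch}
We construct the cuts and the functions from the root downwards. Along any branch of the
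recursion, the scales of the cuts do not decrease. A \emph{phase} is a maximal sequence of
consecutive cuts of the same scale $\sigma$ on a branch. In this phase we use the unit
$\eta=\sigma/(L+1)$.

\smallskip\noindent\emph{Sketches.}
A \emph{step} at $f$ is a function $e\mapsto\pm\eta\,\one[e\ge f]$. A \emph{sketch} is the sum
of a constant multiple of $\eta$ and some steps, each of which is attached to a dyadic interval.

To \emph{insert} a function $h$ on a cell, write it as a constant plus $h^+-h^-$. Here $h^+$ and
$h^-$ are non-decreasing and vanish on the first edge, and their variations add up to that of
$h$. Round the constant and $h^+$ down, and $h^-$ up, to multiples of $\eta$. This lowers $h$ by
less than $3\eta$. If $h$ has variation $t$, the result consists of a constant and at most
$t/\eta+1$ steps.

We add these steps one by one. A step at $f$ is attached to the largest dyadic interval
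$I\ni f$ with $|I|>1$ that holds no step yet. We then move it to $\max I+1$ if it is positive,
and to $\min I$ if it is negative. This lowers the function by at most $\eta$, and only on $I$.
If there is no such interval, the step is attached to $\{f\}$ and not moved. A step whose
interval is disjoint from the current cell is constant on the cell, and we absorb it into the
constant. The intervals that hold the remaining steps always form a subtree.

We define $\tilde H'$ as follows. If $m$ is the first cut of its phase, we insert
$\tilde H+H'-H$ into an empty sketch. Otherwise we insert $H'-H$ into a copy of the sketch
$\tilde H$. In both cases $\tilde H'\le\tilde H+H'-H$. By induction, also $\tilde H'\le H'$.

\smallskip\noindent\emph{Cuts.}
Let a cell have minimum scale $\sigma$, and let non-negative masses on its edges be given. To
\emph{halve} the masses, choose an edge $f$ that has at most half of the total mass strictly on
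either side. Cut at the last edge of scale $\sigma$ that is not after $f$, if there is one. If
$f$ still lies in a cell, cut that cell at the first edge of scale $\sigma$ after $f$, if there
is one. This makes one or two cuts, each at an edge of minimum scale in its cell. Every resulting
cell has at most half of the mass or contains no edge of scale $\sigma$.

We cut in \emph{rounds}. A round first halves the number of edges. In each resulting cell that
still contains an edge of scale $\sigma$, it then halves the steps. For this, each step whose
interval lies inside the cell puts unit mass on the first edge of that interval. A new round
begins when the previous one is complete or when the minimum scale of the cell increases.

\smallskip\noindent\emph{The error.}
A round has at most four cuts on any branch, and a phase has at most $L+1$ rounds. So in one
phase, the roundings lose at most $12(L+1)\eta$ on any edge. An edge lies in $L$ dyadic intervals
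of length above $1$, and each of them receives at most one step in the phase. So the moves lose
at most $L\eta$. Hence a phase of scale $\sigma$ increases $H-\tilde H$ by at most $13\sigma$.
The scales of the phases are distinct powers of two, so $H'-\tilde H'\le26\sigma(m)$. This
proves (a).

\smallskip\noindent\emph{The number of steps.}
By Lemma~\ref{lem:cells}(c), there is a number $R=O(L)$ such that $H'-H$ always has variation at
most $(R-1)\eta$. Let $Q=6R+4L$. We show by induction that every sketch has at most $2Q$ steps,
and that it has at most $Q$ steps when a round begins in the middle of a phase.

A round that begins a phase inherits at most $2Q$ steps of height at most $\eta/2$. They have
variation at most $Q\eta$, so they account for at most $Q$ steps in the new sketch. Thus every
round effectively starts with at most $Q$ steps, and each cut adds at most $R$. During the round
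there are at most $Q+4R\le2Q$ steps.

Now consider a cell at the end of a round in which the phase continues. Before the second
halving there were at most $Q+2R$ steps. At most half of them have their interval inside the new
cell. Each other surviving step has an interval of length above $1$ that contains one of the two
boundary edges, so there are at most $2L$ of those. The second halving itself adds at most $2R$
steps. The total is at most $(Q+2R)/2+2L+2R=Q$.

So $\tilde H'$ has $O(L)$ steps, located at anchors of a subtree with $O(L)$ members. By
Proposition~\ref{prop:short}, their sorted positions have a short description. Their signs take
$O(L)$ bits. By (a) and Lemma~\ref{lem:cells}(c), we have $|\tilde H'|\le(M+26)\sigma(m)$. So the
constant is $\eta$ times an integer with $O(L)$ bits. This proves (b).\qed

\end{document}
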